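\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\LL{{\mathbb L}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cN{{\mathcal N}}
\def\cV{{\mathcal V}}
\def\cA{{\mathcal A}}
\def\one{\mathbf 1}
\def\ee{\mathbf e}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Random walks on the supercritical contact process]{A quenched invariance principle for random walks on the supercritical contact process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a random walk on $\Z^d$ whose jump rates are local functions of a supercritical contact process. Mountford and Vares \cite{MV} proved an annealed central limit theorem for $d=1$. We prove the quenched invariance principle in every dimension and for every supercritical infection rate. No ellipticity is assumed, and the jumps need only a second moment. If they have an exponential moment, we also obtain an annealed local limit theorem and the optimal Berry--Esseen bound.
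\end{abstract}

\maketitle

\section{Introduction}

Let $(\xi_t)_{t\ge0}$ be the contact process on $\Z^d$, $d\ge1$, with infection rate $\lambda>\lambda_c(d)$ and upper invariant measure $\bar\nu$. Let $(X_t)_{t\ge0}$ be a walk started at the origin which, given $\xi$, jumps from $x$ to $x+z$ at time $t$ with rate
$$
g_z(\theta_x\xi_t),\qquad\text{where }\ \theta_x\eta(y)=\eta(x+y).
$$
The functions $g_z\ge0$, $z\in\Z^d\setminus\{0\}$, depend only on the spins in $B(R)$ for a fixed integer $R\ge1$. Here $B(r)=\{x\in\Z^d:|x|\le r\}$ and $|\cdot|$ is the maximum norm. Our only assumption on the rates is
\begin{equation}\label{mom}
0<\sum_z|z|^2\,\|g_z\|_\infty<\infty .
\end{equation}
Let $J=\{z:g_z\not\equiv0\}$, and let $\LL$ be the subgroup of $\Z^d$ generated by $J$. We write $P^\xi$ for the law of the walk given $\xi$ (the quenched law) and $P$ for the joint law (the annealed law).

\begin{theorem}\label{thm1}
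Let $d\ge1$ and $\lambda>\lambda_c(d)$, and assume \eqref{mom}. There exist $v\in\R^d$ and a covariance matrix $\Sigma$ with the following property. If $\xi_0$ has a translation invariant law giving no mass to the empty configuration, then for almost every $\xi$ we have $X_t/t\to v$ $P^\xi$-a.s., and under $P^\xi$ the process
$$
W^t(s)=\frac{X_{ts}-vts}{\sqrt t},\qquad s\ge0,
$$
converges in law, as $t\to\infty$, to Brownian motion with covariance $\Sigma$. Moreover, $u\cdot\Sigma u>0$ unless $u$ is orthogonal to $J$.
\end{theorem}

Let $\gamma_t$ be the density of $N(vt,t\Sigma)$ with respect to Lebesgue measure on the linear span of $\LL$, normalized so that $\LL$ has covolume one.

\begin{theorem}\label{thm2}
Assume in addition that $\sum_ze^{\epsilon|z|}\|g_z\|_\infty<\infty$ for some $\epsilon>0$, and that $\xi_0$ has law $\bar\nu$. Then there are $c,C\in(0,\infty)$ such that for all $t\ge1$ and $a\ge0$,
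\begin{gather}
\sum_{x\in\LL}\big|P(X_t=x)-\gamma_t(x)\big|\le\frac C{\sqrt t},\label{llt}\\
P(|X_t-vt|\ge a)\le Ce^{-c\min(a^2/t,\,a)}.\label{tail}
\end{gather}
If $u\cdot\Sigma u=1$, the distribution function of $u\cdot(X_t-vt)/\sqrt t$ is uniformly within $C_u/\sqrt t$ of the standard normal one.
\end{theorem}

{\it Remark:} The second moment in \eqref{mom} is necessary already when the $g_z$ are constant. The order $t^{-1/2}$ in the last assertion cannot be improved, because the coordinates of $X_t$ are integers.

\medskip
The model was introduced by den Hollander and dos Santos \cite{dHS}. For a class of nearest neighbour walks on $\Z$ they proved the law of large numbers for all $\lambda>\lambda_c$, and the annealed invariance principle when the local drifts are smaller than the speed of the infection. They expected that restriction to be unnecessary and the results to extend to $d\ge2$. The closest work to ours is that of Mountford and Vares \cite{MV}, who proved the annealed central limit theorem in equilibrium for $d=1$, bounded jumps, general local rates and all $\lambda>\lambda_c$. Their proof uses the fact that infection paths in one dimension cannot pass each other without meeting.

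For $d\ge2$, laws of large numbers were obtained in \cite{BH} when the rates depend only on the spin under the walker, and in \cite{Be} for local rates when $\lambda$ is large or the walk is slow. The general laws of large numbers of \cite{BHT,A} are one dimensional. The annealed and quenched central limit theorems of \cite{RV,BV} require uniform mixing, which the supercritical contact process lacks. There are also central limit theorems for walks that move backwards in time through a contact process: a quenched one for the walk on the backbone of oriented percolation \cite{BCDG}, and an annealed one in a perturbative regime \cite{BCD}. For the present model we know of no earlier central limit theorem for $d\ge2$ that covers all $\lambda>\lambda_c$, and of no quenched one in any dimension.

As in \cite{AdHR,MV}, the walk forgets its past during periods when it attempts no jump. As in \cite{dHS}, we recentre the Harris system at the walker. The new point is to recentre only at multiples of a large constant $T$. The number of possible recentrings is then polynomial in $T$ per step, while the memory of the contact process decays exponentially in $T$. One union bound therefore controls all trajectories at once, and gives times after which walks with different pasts have the same increments (Section~\ref{s:cut}). For the quenched statement we use the variance method of Bolthausen and Sznitman \cite{BS}, in the form given by Berger and Zeitouni \cite{BZ}, which reduces it to counting the encounters of two walks.

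We generate $X$ as follows. Put $m_z=2\|g_z\|_\infty$ and $M=\sum_zm_z$. The \emph{clock} is a Poisson process of rate $M$, independent of $\xi$, whose points we call \emph{rings}. Each ring carries two independent marks: a \emph{proposal} $Z$ with $P(Z=z)=m_z/M$, and a variable $U$ uniform on $[0,1]$. At a ring $t$ the walk jumps by $Z$ if $U\le g_Z(\theta_{X_{t-}}\xi_t)/m_Z$, and otherwise stays where it is.

Let $S(s,t]$ be the sum of $R+|Z|$ over the rings in $(s,t]$, and let $S_t=S(0,t]$. For $s<t$ we have $|X_t-X_s|\le S(s,t]$, and if $t$ is a ring then the spins read by the walk at time $t$ lie in $X_s+B(S(s,t])$. By the Mecke formula, for deterministic $f\ge0$,
\begin{equation}\label{mecke}
E\sum_{\text{rings }t>s}S(s,t]\,f(t)\le C\int_s^\infty(1+t-s)f(t)\,dt .
\end{equation}
The constants $c,C\in(0,\infty)$ depend on $d$, $\lambda$ and the rates, and may change from line to line. Paths are regarded as elements of Skorokhod space.

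\section{Some facts about the contact process}\label{s:cp}

A Harris system $H$ on $\Z^d\times\R$ consists of independent Poisson processes of death marks, of rate $1$ at each site, and of links, of rate $\lambda$ on each nearest neighbour edge. An infection path moves forward in time, may cross links, and avoids death marks. We identify a configuration with its set of infected sites.

For $s\le t$, put $\xi^{s,\eta}_t(x)=1$ if an infection path leads from $\eta\times\{s\}$ to $(x,t)$, and $\xi^{s,\eta}_t(x)=0$ otherwise. When $\eta=\Z^d$ we write $\xi^s_t$. As $s\downarrow-\infty$, $\xi^s_t$ decreases to a stationary contact process $\xi^{-\infty}_t$ with marginal $\bar\nu$.

We use two known results. The first is \cite[Theorem I.2.30]{Li}, which rests on \cite{BG}. The second is part of the shape theorem, see \cite[Theorem 3]{GM}; it is needed only for initial laws other than $\bar\nu$.

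\begin{proposition}\label{known}
Let $\lambda>\lambda_c(d)$ and let $\tau$ be the extinction time of $\xi^{0,\{0\}}$.
\begin{itemize}
\item[(i)] There are $c_0>0$ and $C_0\ge1$ with $P(t<\tau<\infty)\le C_0e^{-c_0t}$ for all $t\ge0$.
\item[(ii)] There is $a_0>0$ such that, a.s.\ on $\{\tau=\infty\}$, we have $\xi^{0,\{0\}}_t=\xi^0_t$ on $B(a_0t)$ for all large $t$.
\end{itemize}
\end{proposition}

Let $-\infty\le s\le s'\le t$. If $\xi^s_t(x)\ne\xi^{s'}_t(x)$, then the dual process started from $(x,t)$ lives for time $t-s'$ and later dies. By self-duality,
\begin{equation}\label{one}
P\big(\xi^s_t(x)\ne\xi^{s'}_t(x)\big)\le C_0e^{-c_0(t-s')}.
\end{equation}
Put $b=c_0/(2d)$. A union bound and the inequality $\min(1,a)\le a^{1/d}$ give
\begin{equation}\label{ball}
P\big(\xi^s_t\ne\xi^{s'}_t\text{ somewhere in }B(r)\big)\le Cre^{-2b(t-s')},\qquad r\ge1.
\end{equation}

\begin{lemma}\label{pattern}
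There is $q_0>0$ such that $P(\xi^0_t=\zeta\text{ on }B(R))\ge q_0$ for all $t\ge1$ and all $\zeta\in\{0,1\}^{B(R)}$.
\end{lemma}

\begin{proof}
We have $\xi^0_{t-1}(0)=1$ with probability at least $P(\tau=\infty)>0$. Independently, the following has a fixed positive probability. During $(t-1,t-\frac12]$ there is no death mark in $B(R)$, and links carry the infection from the origin to all of $B(R)$. During $(t-\frac12,t]$ no link touches $B(R)$, and the sites of $B(R)$ with a death mark are exactly the zeros of $\zeta$.
\end{proof}

\begin{lemma}\label{speed}
There is $\beta<\infty$ such that for $L\ge1$, outside probability $e^{-L}$, every infection path of duration at most $L$ ending at a given point $(x,t)$ stays in $x+B(\beta L)$.
\end{lemma}

\begin{proof}
The expected number of time-ordered chains of $k$ adjacent links in $[t-L,t]$ that end at $x$ is $(2d\lambda L)^k/k!$. Take $k=\lceil\beta L\rceil$ with $\beta$ large.
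\end{proof}

\section{A Lyapunov function}\label{s:V}

The following quantity measures how long the walk can distinguish the initial configuration $\eta$ from full occupancy:
$$
V(\eta)=E\sum_{\text{rings }t>0}e^{bt}\,\one\big\{\xi^{0,\eta}_t\ne\xi^0_t\text{ somewhere in }B(S_t)\big\}\in[0,\infty].
$$
By Markov's inequality, for $a\ge0$,
\begin{equation}\label{markov}
P\big(\xi^{0,\eta}_t=\xi^0_t\text{ on }B(S_t)\text{ for all rings }t>a\big)\ge1-e^{-ba}V(\eta).
\end{equation}

\begin{lemma}\label{drift}
There is $C_1<\infty$ such that $\int V\,d\bar\nu\le C_1$ and, if $\xi_0=\eta$,
$$
E\,V(\theta_{X_s}\xi_s)\le e^{-bs}V(\eta)+C_1,\qquad s\ge0.
$$
The same bound holds for $E\,V(\xi_s)$.
\end{lemma}

\begin{proof}
For the first claim take $\eta=\xi_0^{-\infty}$ and use \eqref{ball} and \eqref{mecke}. For the second, the Markov property gives
$$
E\,V(\theta_{X_s}\xi_s)=E\sum_{\text{rings }t>s}e^{b(t-s)}\one\big\{\xi^{0,\eta}_t\ne\xi^s_t\text{ somewhere in }X_s+B(S(s,t])\big\}.
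$$
The event in the indicator implies one of two things. Either $\xi^{0,\eta}_t\ne\xi^0_t$ somewhere in $B(S_t)$, or there is an integer $0\le j<s$ such that
$$
\xi^j_t\ne\xi^{(j+1)\wedge s}_t\quad\text{somewhere in }X_j+B(S(j,t]).
$$
The first alternative contributes at most $e^{-bs}V(\eta)$. In the second, $X_j$ is independent of the Harris system and the clock after time $j$. So by \eqref{ball} and \eqref{mecke}, the index $j$ contributes at most
$$
C\int_s^\infty e^{b(t-s)}(1+t-j)e^{-2b(t-j-1)}\,dt\le Ce^{-b(s-j)},
$$
and the sum over $j$ is bounded. We used only that $X$ is adapted and that $|X_s-X_j|\le S(j,s]$. The argument therefore also applies to the constant path.
\end{proof}

Next we approximate the environment by one with finite range of dependence. Let $\xi_0=\eta$ and $L\ge1$. Let $\xi^{[L]}_t(x)$ be the indicator that $(x,t)$ is reached by an infection path which stays in $x+B(\beta L)$ and starts from $\eta\times\{0\}$ if $t\le L$, or from $\Z^d\times\{t-L\}$ if $t>L$. Let $X^{[L]}$ be the walk that uses the clock of $X$ but reads $\xi^{[L]}$.

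\begin{lemma}\label{local}
We have $X^{[L]}=X$ on $[0,t]$ outside probability
$$
C(1+t)^2e^{-cL}+e^{-bL}V(\eta).
$$
\end{lemma}

\begin{proof}
Let $\xi^*_s=\xi^{0,\eta}_s$ for $s\le L$ and $\xi^*_s=\xi^0_s$ for $s>L$. Lemma \ref{speed} and \eqref{one} give $P(\xi^{[L]}_s(x)\ne\xi^*_s(x))\le Ce^{-cL}$. As in \eqref{ball}, the two configurations differ somewhere in $B(r)$ with probability at most $Cre^{-cL}$. By \eqref{mecke}, outside probability $C(1+t)^2e^{-cL}$ they agree on $B(S_s)$ at every ring $s\le t$. Now apply \eqref{markov} with $a=L$.
\end{proof}

\section{Cut times}\label{s:cut}

Choose a finite set $J_0\subseteq J$ that generates $\LL$, and put
$$
q=q_0\min_{z\in J_0}m_z/M\in(0,1].
$$
Let $T\ge1$ be a constant, to be fixed in Lemma \ref{cover}. Take independent \emph{slabs} $\omega_k$, $k\in\Z$, where $\omega_k$ consists of a Harris system and an independent marked clock on the time interval $(kT,(k+1)T]$. Let $r_k$ be the number of rings in $\omega_k$, and let $\sigma_k=S(kT,(k+1)T]$. We call $k$ \emph{idle} if $r_k=0$, which has probability $p=e^{-MT}$. Let $\cN$ be the $\sigma$-field generated by the variables $r_k\wedge2$, $k\in\Z$.

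For a sequence $y=(y_k)$ of sites, let $H[y]$ be obtained by translating the Harris system of $\omega_k$ by $y_k$, for each $k$. For deterministic $y$ this is again a Harris system, independent of the clock. We call $y$ \emph{admissible} if $|y_{k+1}-y_k|\le\sigma_k$ for all $k$.

Given $m\in\Z$ and a configuration $\eta$, we build a walk $X^{m,\eta}$ and its environment on $[mT,\infty)$. At time $mT$ the walk is at the origin and the environment is $\eta$. Then, successively for $k\ge m$, both are run through the $k$th slab translated by
$$
y_k=X^{m,\eta}_{kT}.
$$
This sequence is admissible. Since $y_k$ is determined by earlier slabs, the translated slabs are still independent and have their original laws. Hence $X^{m,\eta}$ and its environment have the law described in the introduction, up to a shift of time.

We write $X^m$ when $\eta=\Z^d$. We write $\bar X$ for the equilibrium walk obtained by taking $y_k=0$ for $k<0$, $m=0$ and $\eta=\xi^{-\infty}_0$. All these walks use the same slabs, but in general they live in different Harris systems.

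An integer interval $D=[m,n]$ with $n\ge m+2$ is a \emph{defect} if there are an admissible $y$, a ring $t$ of $\omega_n$ and a site $x\in y_n+B(\sigma_n)$ such that
$$
\xi^{mT}_t(x)\ne\xi^{(m+1)T}_t(x)\quad\text{in }H[y].
$$
This event depends only on the slabs $\omega_k$, $k\in D$, and does not depend on their uniform variables $U$. An integer is \emph{covered} if it belongs to some defect.

\begin{lemma}\label{cover}
One can fix $T$ so that for every finite $I\subseteq\Z$,
$$
P(\text{every point of }I\text{ is covered}\mid\cN)\le(q/8)^{|I|}.
$$
\end{lemma}

\begin{proof}
Condition first on the whole clock. In the definition of a defect we may take $y_m=0$, and then there are at most $\prod_{k\in D}(2\sigma_k+1)^{d+1}$ choices of $(y_{m+1},\dots,y_n,t,x)$. We have $t-(m+1)T\ge(n-m-1)T\ge|D|T/3$, where $|D|=n-m+1$. By \eqref{one}, the conditional probability that $D$ is a defect is at most
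$$
\min\Big(1,\ C_0e^{-c_0T|D|/3}\prod_{k\in D}(2\sigma_k+1)^{d+1}\Big)
\le\prod_{k\in D}\Big(C_0e^{-c_0T/(3d+3)}(2\sigma_k+1)\Big).
$$
Given $\cN$ the slabs are independent, and $E[\sigma_k\mid\cN]\le CT$ with $C$ independent of $T$. Therefore
$$
P(D\text{ is a defect}\mid\cN)\le\delta^{|D|},\qquad\delta=CTe^{-c_0T/(3d+3)},
$$
and these events are conditionally independent for disjoint intervals.

Suppose that every point of $I$ is covered. Take a minimal cover of $I$ by defects and order it by left endpoints. By minimality each of its intervals meets $I$, those of odd rank are pairwise disjoint, and so are those of even rank. One of these two families has total length at least $|I|/2$. We sum over all such families. For $\delta<1$ this bounds the probability in the lemma by
$$
\delta^{|I|/4}\prod_{D:\,D\cap I\ne\varnothing}\big(1+\delta^{|D|/2}\big)
\le\Big(\delta^{1/4}\exp\sum_{l\ge3}l\,\delta^{l/2}\Big)^{|I|}.
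$$
Since $\delta\to0$ as $T\to\infty$, the lemma follows.
\end{proof}

From now on $T$ is fixed. We call $k$ a \emph{cut} if it is idle and no defect contains both $k-1$ and $k$. An idle integer that is not covered is a cut. So if $I$ is the set of idle points among $n$ given integers, then
\begin{equation}\label{nocut}
E\big[4^{|I|}\,\one\{\text{none of the $n$ integers is a cut}\}\big]\le E\,2^{-|I|}=(1-p/2)^n .
\end{equation}

\begin{lemma}\label{cut}
Let $k$ be a cut, let $y$ be admissible and let $-\infty\le m\le k$. Then for every $n\ge k$ and every ring $t$ of $\omega_n$,
\begin{equation}\label{agree}
\xi^{mT}_t=\xi^{kT}_t\quad\text{on }y_n+B(\sigma_n),\text{ in }H[y].
\end{equation}
Consequently $X^m_t-X^m_{kT}=X^k_t$ for all $t\ge kT$ and all integers $m\le k$. If $k\ge0$, then also $\bar X_t-\bar X_{kT}=X^k_t$ for $t\ge kT$.
\end{lemma}

\begin{proof}
As $k$ is idle, $n\ge k+1$. For $j<k$ the interval $[j,n]$ has at least three points and contains $k-1$ and $k$, so it is not a defect. Hence $\xi^{jT}_t=\xi^{(j+1)T}_t$ on $y_n+B(\sigma_n)$. This proves \eqref{agree}, the case $m=-\infty$ being a limit.

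Now let $y$ be the sequence produced by $X^m$ or $\bar X$. By \eqref{agree}, after time $kT$ this walk reads the values of $\xi^{kT}$ in a Harris system whose slabs are placed at its own positions. After translation by $-y_k$, this is the recursion that defines $X^k$.
\end{proof}

\begin{proposition}\label{couple}
For every $\eta$ and $a\ge0$, the difference $X^{0,\eta}-X^0$ is constant on $[a,\infty)$ outside probability $C(1+V(\eta))e^{-ca}$. When this happens,
$$
\sup_{t\ge0}|X^{0,\eta}_t-X^0_t|\le2S_a .
$$
\end{proposition}

\begin{proof}
We may assume $a=2nT$ with $n\ge1$. Apply \eqref{markov} in the Harris system built by $X^{0,\eta}$. Outside probability $e^{-bnT}V(\eta)$, the spins read by this walk after time $nT$ agree with those of $\xi^0$. By \eqref{nocut}, outside probability $(1-p/2)^n$ there is a cut $k\in[n,2n)$. By \eqref{agree} the walk then reads the values of $\xi^{kT}$ after time $kT$, so its increments from then on are those of $X^k$. The same is true of $X^0$.
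\end{proof}

\section{The speed and the covariance}\label{s:ann}

We first prove the annealed invariance principle, by Gordin's martingale approximation \cite{G}.

\begin{proposition}\label{annealed}
There are $v$ and $\Sigma$ with the following properties. If $\xi_0=\eta$ and $V(\eta)<\infty$, then $X_t/t\to v$ a.s. If $(\eta^t)$ is a family of configurations with $\log(1+V(\eta^t))=o(\sqrt t)$, then the annealed law of $W^t$ for $\xi_0=\eta^t$ converges to that of Brownian motion with covariance $\Sigma$. Both conclusions hold when $\xi_0$ has law $\bar\nu$.
\end{proposition}

\begin{proof}
Let $\cG_n=\sigma(\omega_k:k\le n)$ and $\Delta^m_n=X^m_{(n+1)T}-X^m_{nT}$. By \eqref{nocut} there is a.s.\ a cut to the left of $n$, so by Lemma \ref{cut} the limit $\Delta_n=\lim_{m\to-\infty}\Delta^m_n$ exists. The sequence $(\Delta_n)$ is stationary, ergodic and adapted to $(\cG_n)$. Also $|\Delta_n|\le\sigma_n$, which is in $L^2$ by \eqref{mom}. Put $v=E\Delta_0/T$.

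For $n\ge1$, the variable $\Delta^1_n$ is independent of $\cG_0$, and it equals $\Delta_n$ if there is a cut in $[1,n]$. Hence
$$
E[\Delta_n\mid\cG_0]-vT=E[\Delta_n-\Delta^1_n\mid\cG_0]-E[\Delta_n-\Delta^1_n].
$$
This variable is bounded by $4E\sigma_0$, and by Cauchy--Schwarz its $L^1$ norm is at most $4\|\sigma_0\|_2(1-p/2)^{n/2}$. Its $L^2$ norm thus decays exponentially, and
$$
\psi_n=\sum_{j>n}\big(E[\Delta_j\mid\cG_n]-vT\big)
$$
is a stationary sequence in $L^2$. The variables $\Delta_n-vT+\psi_n-\psi_{n-1}$ are stationary, ergodic, square integrable martingale differences, so they satisfy the invariance principle \cite[Section 18]{Bi}. Let $T\Sigma$ be their covariance matrix.

By square integrability, $\max_{0\le k\le n}(|\psi_k|+\sigma_k)/\sqrt n\to0$ a.s. From the first nonnegative cut on, $\Delta^0_n=\Delta_n$. So $X^0$ satisfies the invariance principle and, by the ergodic theorem, the strong law. Proposition \ref{couple} transfers the strong law to $X^{0,\eta}$. With $a=\epsilon\sqrt t$ and $\epsilon$ arbitrarily small, it also shows that $t^{-1/2}\sup_s|X^{0,\eta^t}_s-X^0_s|\to0$ in probability. Finally, $V<\infty$ $\bar\nu$-a.s.\ by Lemma \ref{drift}.
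\end{proof}

To bound $\Sigma$ from below we extract independent Bernoulli variables from the walk. This device is familiar from local limit theorems \cite{Mc}.

\begin{lemma}\label{char}
For all $z\in J_0$, $u\in\R^d$ and $t\ge1$,
$$
\big|Ee^{iu\cdot\bar X_t}\big|\le Ce^{-ct}+|\cos(u\cdot z/2)|^{ct}.
$$
\end{lemma}

\begin{proof}
Let $\zeta\in\{0,1\}^{B(R)}$ maximize $g_z$. When the walk reads $\zeta$, it accepts the proposal $z$ with probability $1/2$. Let $I$ be the set of $k\in\{1,4,7,\dots\}$ with $(k+2)T\le t$ and $(r_{k-1},r_k,r_{k+1})=(0,1,0)$. Call $k\in I$ \emph{suitable} if the ring of $\omega_k$ has proposal $z$ and $X^{k-1}$ reads $\zeta$ at this ring. Call it \emph{free} if it is suitable and not covered.

Let $F_1$, $F_2$ and $F$ be the numbers of suitable, covered and free points of $I$, so that $F\ge F_1-F_2$. Given $\cN$, the points of $I$ are suitable independently, each with probability at least $q$ by Lemma \ref{pattern}. Since $2^{F_2}$ counts the subsets of $I$ whose points are all covered, Lemma \ref{cover} gives $E[2^{F_2}\mid\cN]\le(1+q/8)^{|I|}$. By Cauchy--Schwarz,
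$$
E[2^{-F/2}\mid\cN]\le\big((1-q/2)(1+q/8)\big)^{|I|/2}\le(1-q/4)^{|I|/2}.
$$
The variable $|I|$ is binomial with at least $t/(3T)-1$ trials and a fixed positive success probability. Hence $P(F\le ct)\le Ce^{-ct}$.

If $k$ is free, then $k+1$ is a cut. So is $k-1$, because a defect cannot end at an idle integer. The set of free points does not depend on the uniform variables. Condition on everything except the uniform variables of the free slabs. By Lemma \ref{cut}, the displacement of $\bar X$ during $((k-1)T,(k+1)T]$, for $k$ free, is $z\one\{U\le1/2\}$, where $U$ is the uniform variable of $\omega_k$. By the same lemma, its displacements during the remaining time intervals are fixed by the conditioning. So conditionally $\bar X_t$ is a constant plus $z$ times a binomial $(F,1/2)$ variable, and the lemma follows.
\end{proof}

\begin{corollary}\label{positive}
We have $u\cdot\Sigma u>0$ unless $u$ is orthogonal to $J$.
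\end{corollary}

\begin{proof}
If $u$ is not orthogonal to $J$, then $u\cdot z\ne0$ for some $z\in J_0$. Apply Lemma \ref{char} to $u/\sqrt t$ and let $t\to\infty$. This gives $e^{-u\cdot\Sigma u/2}\le e^{-c(u\cdot z)^2/8}<1$.
\end{proof}

\section{Two walks in one environment}\label{s:two}

Let $X$ and $X'$ be walks with independent clocks in the same contact process $\xi$, which is built from an ordinary Harris system $H$. The \emph{state} $(\xi_t,X_t,X'_t)$ is a Markov process, and we allow arbitrary initial states. Fix a coordinate vector $\ee$ with $\ee\cdot\Sigma\ee>0$, and put
$$
Y_t=\ee\cdot(X_t-X'_t),\qquad\cV_t=V(\theta_{X_t}\xi_t)+V(\theta_{X'_t}\xi_t).
$$
By Lemma \ref{drift},
\begin{equation}\label{drift2}
E\cV_t\le e^{-bt}\cV_0+2C_1 .
\end{equation}
A state is \emph{$\ell$-good} if $|Y|\ge\ell$ and $\cV\le\exp(\ell^{1/3})$. We separate the walks scale by scale, as is done for another model in \cite{BCDG}. Fix $\alpha\in(0,1/2)$; the constants in this section may depend on it.

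\begin{lemma}\label{step}
There are $A\ge2$ and $\ell_0\ge1$ such that, for $\ell\ge\ell_0$ and any $\ell$-good initial state, the following has probability at least $A^{-1-\alpha}$: we have $|Y_s|\ge\ell/2$ for all $s\le A^2\ell^2$, and the state at time $A^2\ell^2$ is $A\ell$-good.
\end{lemma}

\begin{proof}
Let $\pi$ be the law of two independent real Brownian motions with variance $\ee\cdot\Sigma\ee$ on $[0,A^2]$. In the space of pairs of continuous paths consider the open sets
\begin{align*}
O&=\{(\varphi,\varphi'):1+\varphi-\varphi'>\tfrac12\text{ on }[0,A^2]\},\\
O_1&=O\cap\{1+\varphi(A^2)-\varphi'(A^2)>A\}.
\end{align*}
By the reflection principle, $\pi(O_1)\ge c/A$ with $c$ independent of $A\ge2$. Fix $A$ so that $\pi(O_1)\ge2A^{-1-\alpha}$.

Suppose the conclusion fails for a sequence of $\ell$-good states with $\ell\to\infty$. By symmetry we may assume $Y_0\ge\ell$. Put
$$
w(s)=\ell^{-1}\,\ee\cdot(X_{\ell^2s}-X_0-v\ell^2s),\qquad0\le s\le A^2,
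$$
and define $w'$ in the same way from $X'$. By Proposition \ref{annealed}, each of $w$ and $w'$ converges in law to Brownian motion. Along a subsequence, the pair converges to a law $\pi^*$ on pairs of continuous paths. We claim that $\pi^*$ and $\pi$ agree on subsets of $O$.

Fix $(\varphi,\varphi')\in O$. Let $f$ and $f'$ be bounded continuous functionals that vanish outside the uniform balls of radius $1/8$ around $\varphi$ and $\varphi'$, respectively. By Lemma \ref{local} with $L=\sqrt\ell$, we may let both walks read $\xi^{[L]}$, at the cost of an event of probability $o(1)$. Then $f(w)$ can be evaluated by running the first walk only until $w$ leaves the tube of radius $1/8$ around $\varphi$. Since $L=o(\ell)$ and $\varphi$ is uniformly continuous, for large $\ell$ this uses only the first clock and the part of $H$ in
$$
\big\{(x,t):\ 0\le t\le A^2\ell^2,\ \ |\ee\cdot(x-X_0-vt)-\ell\varphi(t/\ell^2)|\le\ell/5\big\}.
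$$
The corresponding region for $f'(w')$ is disjoint from this one, because $Y_0+\ell(\varphi-\varphi')>\ell/2$. Hence
$$
E[f(w)f'(w')]-E[f(w)]\,E[f'(w')]\to0 .
$$
So $\pi^*$ and $\pi$ agree on subsets of the product of the two open balls. Countably many such products cover $O$, which proves the claim.

Skorokhod convergence to a continuous path is uniform. By the portmanteau theorem, the inequalities defining $O_1$ therefore hold for $(w,w')$ with probability at least $2A^{-1-\alpha}-o(1)$. They imply the required bounds on $Y$. By \eqref{drift2}, $P\big(\cV_{A^2\ell^2}>\exp((A\ell)^{1/3})\big)\to0$. This is a contradiction.
\end{proof}

The next lemma takes the place of ellipticity.

\begin{lemma}\label{start}
There are $\ell_1\ge\ell_0$, $t_1<\infty$ and $c>0$ such that, for $n\ge1$ and any initial state with $\cV_0\le n$, the state at time $t_1+b^{-1}\log n$ is $\ell_1$-good with probability at least $c$.
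\end{lemma}

\begin{proof}
Put $K=2+4C_1$. By \eqref{drift2}, at time $b^{-1}\log n$ we have $\cV\le K$ with probability at least $1/2$. It thus suffices to start from a state with $\cV_0\le K$ and to consider time $t_1$.

Choose $\ell_1\ge\ell_0$ with $\exp(\ell_1^{1/3})\ge4(K+2C_1)$. By Proposition \ref{annealed} and the choice of $\ee$, there is $t_1$ such that $P(|\ee\cdot X_{t_1}-a|<\ell_1)\le1/4$ for all these states and all $a\in\R$. Condition on the event that the clock of $X'$ does not ring in $(0,t_1]$. This event has probability $e^{-Mt_1}$ and is independent of $(\xi,X)$. Conditionally, $|Y_{t_1}|<\ell_1$ has probability at most $1/4$. By Lemma \ref{drift}, including its last assertion, $\cV_{t_1}$ has conditional mean at most $K+2C_1$. So it exceeds $\exp(\ell_1^{1/3})$ with conditional probability at most $1/4$.
\end{proof}

\begin{proposition}\label{meet}
If $\xi_0$ has law $\bar\nu$ and $X_0=X'_0=0$, then for all $n\ge1$,
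$$
\sum_{k=0}^nE\,\frac1{1+|Y_k|}\le Cn^{1/2+3\alpha}.
$$
\end{proposition}

\begin{proof}
We may take $n$ large. Start from an $\ell$-good state with $\ell_0\le\ell\le\sqrt n$, and apply Lemma \ref{step} at the scales $\ell,A\ell,A^2\ell,\dots$ until time $n$ is reached. This takes at most $1+\log_A(\sqrt n/\ell)$ steps. The step at scale $A^j\ell$ ends by time $2A^{2j+2}\ell^2$, and if it succeeds then $|Y|\ge A^j\ell/2$ throughout it. Thus
\begin{equation}\label{esc1}
P\big(|Y_s|\ge c\sqrt s\text{ for all }s\le n\big)\ge c\,(\ell^2/n)^{(1+\alpha)/2}.
\end{equation}
Together with Lemma \ref{start}, this gives for any initial state with $\cV_0\le n$
\begin{equation}\label{esc2}
P\big(|Y_s|\ge c\sqrt s\text{ for all }s\in[C\log n,n]\big)\ge c\,n^{-(1+\alpha)/2}.
\end{equation}

Return to the equilibrium start, and let $\ell=2^in^\alpha\le\sqrt n$ with $i\ge0$ an integer. Call an integer $k\in[0,n]$ a \emph{visit} if $\ell\le|Y_k|<2\ell$ and $\cV_k\le n$. The state at a visit is $\ell$-good. Call a visit $k$ \emph{late} if there is no visit after time $k+C\ell^2$. For suitable $C$, the Markov property and \eqref{esc1} give
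$$
P(k\text{ is a late visit})\ge c\,(\ell^2/n)^{(1+\alpha)/2}\,P(k\text{ is a visit}).
$$
There are never more than $C\ell^2+1$ late visits. So the expected number of visits is at most $C\ell n^{(1+\alpha)/2}$, and they contribute at most $Cn^{(1+\alpha)/2}$ to the sum. There are $O(\log n)$ values of $\ell$.

The same argument with \eqref{esc2} shows that the expected number of $k$ with $|Y_k|<n^\alpha$ and $\cV_k\le n$ is at most $Cn^{2\alpha}n^{(1+\alpha)/2}$. Times with $|Y_k|\ge\sqrt n$ contribute at most $2\sqrt n$. Times with $\cV_k>n$ contribute at most $C$, since $E\cV_k\le4C_1$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

The main step is a bound on the variance of quenched expectations.

\begin{proposition}\label{variance}
Let $\xi_0$ have law $\bar\nu$. Let $F$ be a measurable functional of paths on $[0,1]$, bounded by $1$ and $1$-Lipschitz for the uniform norm. For every $\epsilon>0$ and every integer $n\ge1$,
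$$
\Var\big(E^\xi F(W^n)\big)\le C_\epsilon\,n^{-1/2+\epsilon}.
$$
\end{proposition}

\begin{proof}
Take $n$ large. Write $\eta=\xi_0$, $f=F(W^n)$ and $G=E^\xi f=E[f\mid\eta,H]$, and let $L=(\log n)^2$. A quantity is \emph{negligible} if it is $O(n^{-r})$ for every $r$. All such bounds below are uniform in $x$ and $k$. Recall that $EV(\theta_{X_s}\xi_s)\le2C_1$ for all $s$.

The \emph{cell} $(x,k)$ consists of the death marks at $x$, and the links from $x$ in the $d$ positive coordinate directions, during $(k,k+1]$. Let $Q$ be the collection of cells with $|x|\le n^2$ and $0\le k<n$. We have $P(S_n>n^2/2)\le C/n$. By Lemma \ref{local}, outside probability $C/n$ the variable $f$ therefore agrees with a bounded function of $\eta$, the clock and the cells of $Q$. Hence $\|G-E[G\mid\eta,Q]\|_2^2\le C/n$. Also, Proposition \ref{couple} with $a=L$ gives $\Var(E[f\mid\eta])\le CL^2/n$.

Reveal $\eta$ and then the cells of $Q$ one at a time, in an order in which $k$ is nondecreasing. Let $D_{x,k}$ be the increment of the conditional expectation of $f$ when $(x,k)$ is revealed. By orthogonality,
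\begin{equation}\label{doob}
\Var G\le\frac{CL^2}n+\sum_{(x,k)\in Q}\|D_{x,k}\|_2^2 .
\end{equation}

Fix $(x,k)\in Q$ and put $k'=k+1+L$. Replace this cell by an independent copy, keeping everything else, and let $\tilde X$ and $\tilde f$ be the resulting walk and functional. Let $\cF$ be generated by $\eta$, the new copy, and the Harris system and clock up to time $k'$. Put $\Psi=E[f-\tilde f\mid\cF]$. Then $D_{x,k}$ is the conditional expectation of $\Psi$ given $\eta$ and the cells revealed up to and including $(x,k)$. Define
$$
\cA_{x,k}=\{|X_s-x|\le\beta L+R\text{ for some }s\in[k,k']\}\in\cF,\qquad\Theta_k=L+S(k,k'].
$$
We claim that
\begin{equation}\label{infl}
|\Psi|\le Cn^{-1/2}\,\Theta_k\one_{\cA_{x,k}}+\text{a term with negligible $L^2$ norm}.
\end{equation}

The two versions of $\xi^{[L]}$ can differ only in $(x+B(\beta L))\times(k,k']$. Off $\cA_{x,k}$ the walk $X$ reads no spin in this set. By Lemma \ref{local}, applied to $X$ and to $\tilde X$, the probability of $\cA_{x,k}^c\cap\{f\ne\tilde f\}$ is negligible. This proves \eqref{infl} off $\cA_{x,k}$.

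For a path $\varphi$ on $[0,k']$, let $\Phi(\varphi)$ be the mean of $F(W^n)$ for a walk that follows $\varphi$ and then continues with the increments of an independent copy of $X^0$. By the Markov property and Proposition \ref{couple} with $a=L$,
$$
\big|E[f\mid\cF]-\Phi(X|_{[0,k']})\big|\le\frac{2ES_L}{\sqrt n}+2\min\Big(1,\ C\big(1+V(\theta_{X_{k'}}\xi_{k'})\big)e^{-cL}\Big).
$$
The last term is bounded and has negligible mean. The analogous estimate holds for $\tilde f$ and $\tilde X$. Since $X=\tilde X$ up to time $k$,
$$
\big|\Phi(X|_{[0,k']})-\Phi(\tilde X|_{[0,k']})\big|\le2n^{-1/2}S(k,k'].
$$
This completes the proof of \eqref{infl}.

Let primes refer to a second walk in the same environment, as in Section \ref{s:two}. By \eqref{infl} and Jensen's inequality, up to a negligible error,
$$
\|D_{x,k}\|_2^2\le\frac Cn\,E\Big[E[\Theta_k\one_{\cA_{x,k}}\mid\eta,H]^2\Big]
=\frac Cn\,E\big[\Theta_k\Theta'_k\one_{\cA_{x,k}\cap\cA'_{x,k}}\big].
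$$
Let $N$ be the number of rings of the first clock in $(k,k']$. The event $\cA_{x,k}$ occurs for at most $CL^d(N+1)$ sites $x$. On $\cA_{x,k}\cap\cA'_{x,k}$ we have $1+|Y_k|\le C(\Theta_k+\Theta'_k)$. Moreover $(\Theta_k,\Theta'_k,N)$ is independent of $Y_k$. Thus, up to a negligible error,
$$
\sum_{|x|\le n^2}\|D_{x,k}\|_2^2\le\frac{CL^d}n\,E\big[(N+1)\Theta_k\Theta'_k(\Theta_k+\Theta'_k)\big]\;E\,\frac1{1+|Y_k|}.
$$
By \eqref{mom}, the first expectation on the right is at most $CL^4$. We sum over $k$ and conclude from \eqref{doob} and Proposition \ref{meet}, with $3\alpha<\epsilon$.
\end{proof}

Suppose first that $\xi_0$ has law $\bar\nu$. By Proposition \ref{variance} with $\epsilon<1/6$, the variances are summable along $n_j=j^3$. By Proposition \ref{annealed}, $E^\xi F(W^{n_j})$ therefore converges a.s.\ to the Brownian expectation of $F$. The Skorokhod metric is separable and is dominated by the uniform distance, so countably many such $F$ determine weak convergence. Hence for a.e.\ $\xi$ the invariance principle on $[0,1]$ holds along $(n_j)$.

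For $n_{j-1}<t\le n_j$ we have $W^t(s)=\sqrt{n_j/t}\;W^{n_j}(st/n_j)$, and $n_j/n_{j-1}\to1$. So the convergence holds along all $t\to\infty$, and by scaling it holds on every bounded time interval. The strong law and the statement about $\Sigma$ were proved in Proposition \ref{annealed} and Corollary \ref{positive}.

Now let $\eta$ be a.s.\ nonempty, with a translation invariant law, and independent of the two-sided Harris system $H$. We claim that a.s., for every $K$,
\begin{equation}\label{cone}
\xi^{0,\eta}_t=\xi^0_t\quad\text{on }B(Kt)\text{ for all large }t .
\end{equation}
By Proposition \ref{known}(ii) there is $t_*$ such that the events
$$
E_x=\big\{\xi^{0,\{x\}}_t=\xi^0_t\text{ on }x+B(a_0t)\text{ for all }t\ge t_*\big\}
$$
have the same positive probability. They are translates of one event in an i.i.d.\ field, so their covariances tend to zero with the distance. By the second moment method, any infinite deterministic set a.s.\ contains a site $x$ at which $E_x$ occurs. By translation invariance $\eta$ is a.s.\ infinite. So the stationary random set $\Xi=\{x\in\eta:E_x\text{ occurs}\}$ is a.s.\ nonempty.

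By the ergodic theorem, the set $\{y:\operatorname{dist}(y,\Xi)>h\}$ a.s.\ has a density, and this density tends to zero as $h\to\infty$. It follows that $\max_{y\in B(r)}\operatorname{dist}(y,\Xi)=o(r)$. Indeed, holes of radius proportional to $r$ along a sequence $r\to\infty$ would bound all these densities from below by one positive constant. Thus for large $t$ every site of $B(Kt)$ is within distance $a_0t$ of some $x\in\Xi$. Since $\xi^{0,\{x\}}_t\le\xi^{0,\eta}_t\le\xi^0_t$, this gives \eqref{cone}.

Take $K=2ES_1$, and apply \eqref{cone} both to $\eta$ and to $\xi^{-\infty}_0$. For a.e.\ $(\eta,H)$ there is $t_0$ such that $\xi^{0,\eta}_t=\xi^{-\infty}_t$ on $B(Kt)$ for all $t\ge t_0$. By stationarity, for a.e.\ $H$ the conclusions of the theorem hold for the walk in $\xi^{-\infty}$ started from any site at any integer time. Fix $(\eta,H)$ with both properties and an integer $n\ge t_0$. The walk that reads $\xi^{0,\eta}$ up to time $n$ and $\xi^{-\infty}$ afterwards satisfies these conclusions, as one sees by conditioning on its position at time $n$. It coincides with $X$ on the event $\{S_t\le Kt\text{ for all }t\ge n\}$. This event depends only on the clock, and its probability tends to one as $n\to\infty$. The theorem follows.\qed

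\section{Proof of Theorem \ref{thm2}}

Whether $k$ is a cut depends on the slabs on both sides of $k$, so cuts need not divide the walk into independent pieces. Instead we obtain a renewal equation with signed weights by inclusion--exclusion, in the spirit of the lace expansion (compare \cite{HH}). The cuts produce the cancellations that make the weights small. The result is an expansion of the quasi-power type studied in \cite{Hw}.

\begin{proposition}\label{analytic}
Under the assumptions of Theorem \ref{thm2}, there is a neighbourhood of $0$ in $\mathbb C^d$ on which, for all large $t$,
$$
Ee^{u\cdot\bar X_t}=\exp\big(t\Lambda(u)+h_t(u)\big).
$$
Here $\Lambda$ and $h_t$ are analytic and vanish at $0$, and $|h_t|\le C$.
\end{proposition}

\begin{proof}
Write $t=(n-1)T+r$ with $n\ge1$ and $0<r\le T$. For integers $0\le i<j\le n$ put
$$
w(0,j)=\exp(u\cdot\bar X_{jT\wedge t}),\qquad
w(i,j)=\one\{i\text{ idle}\}\exp(u\cdot X^i_{jT\wedge t})\quad(i\ge1),
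$$
and
\begin{equation}\label{kappa}
\kappa(i,j)=\sum_{l\ge1}\ \sum_{i=k_0<\dots<k_l=j}(-1)^{l-1}\,w(k_0,k_1)\cdots w(k_{l-1},k_l).
$$
Regard $w$ and $\kappa$ as strictly upper triangular matrices. Then \eqref{kappa} says that $\mathrm{Id}-\kappa=(\mathrm{Id}+w)^{-1}$. Inverting, we get
\begin{equation}\label{renew}
e^{u\cdot\bar X_t}=\sum_{l\ge1}\ \sum_{0=k_0<\dots<k_l=n}\kappa(k_0,k_1)\cdots\kappa(k_{l-1},k_l).
\end{equation}
For $i\ge1$ the variable $\kappa(i,j)$ depends only on $\omega_i,\dots,\omega_{j-1}$, while $\kappa(0,j)$ depends only on the $\omega_k$ with $k<j$. So the factors in each product in \eqref{renew} are independent.

Suppose that some $k\in(i,j)$ is a cut. By Lemma \ref{cut}, $w(i',j')=w(i',k)w(k,j')$ whenever $i'<k<j'$. The terms of \eqref{kappa} with and without the point $k$ then cancel in pairs, so $\kappa(i,j)=0$. In any case \eqref{kappa} has at most $2^{|I|}$ nonzero terms, where $I$ is the set of idle points in $(i,j)$. Each term is bounded by $\exp(d|u|S(iT,jT])$. By Cauchy--Schwarz and \eqref{nocut},
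$$
E|\kappa(i,j)|\le(1-p/2)^{(j-i-1)/2}\big(Ee^{2d|u|\sigma_0}\big)^{(j-i)/2}.
$$
By the exponential moment assumption, $Ee^{2d|u|\sigma_0}\to1$ as $u\to0$. So there is $\rho\in(1-p,1)$ such that $E|\kappa(i,j)|\le C\rho^{j-i}$ for all small $u$.

Apart from $u$ and $r$, the mean of $\kappa(i,j)$ depends only on $j-i$ and on whether $i=0$ and whether $j=n$. We form the generating functions of these means with weight $s^{j-i}$. Call them $K$ for $0<i<j<n$, $K_1$ for $0=i<j<n$, $K_2$ for $0<i<j=n$, and $K_3$ for $(i,j)=(0,n)$. They are analytic in $(s,u)$ for $|s|<1/\rho$ and small $u$, with local bounds uniform in $r$, and $K$ does not depend on $r$. By \eqref{renew}, for small $s$,
$$
\sum_{n\ge1}s^n\,Ee^{u\cdot\bar X_{(n-1)T+r}}=K_3+\frac{K_1K_2}{1-K}.
$$

When $u=0$ and $i\ge1$, $\kappa(i,j)$ is the indicator that $i$ is idle and $I$ is empty. Hence
$$
1-K(s,0)=1-\frac{ps}{1-(1-p)s}=\frac{1-s}{1-(1-p)s}.
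$$
Fix $s_1\in(1,1/\rho)$. By Rouch\'e's theorem, for small $u$ the function $1-K(\cdot,u)$ has exactly one zero $s(u)$ in $|s|\le s_1$, and it is bounded away from zero on $|s|=s_1$. The zero is simple and analytic in $u$, with $s(0)=1$. The residue theorem gives
$$
Ee^{u\cdot\bar X_t}=a_r(u)\,s(u)^{-n}+O(s_1^{-n}),
$$
uniformly in $r$ and small $u$, where the functions $a_r$ are analytic and uniformly bounded. Taking $u=0$ shows that $a_r(0)=1$.

Shrink the neighbourhood so that $|a_r(u)-1|\le1/4$ for all $r$ and $|s(u)|\le\sqrt{s_1}$. Then $|s(u)^nEe^{u\cdot\bar X_t}-1|\le1/2$ for large $n$. The proposition follows by taking logarithms, with $\Lambda(u)=-T^{-1}\log s(u)$.
\end{proof}

By adjusting the constants, it suffices to prove Theorem \ref{thm2} for large $t$. Cauchy's estimate gives $|h_t(u)|\le C|u|$ near $0$. Comparison with Proposition \ref{annealed} then identifies the first two derivatives of $\Lambda$ at $0$ as $v$ and $\Sigma$. So for small complex $u$,
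\begin{equation}\label{expand}
Ee^{u\cdot(\bar X_t-vt)}=\exp\big(\tfrac t2\,u\cdot\Sigma u+O(t|u|^3+|u|)\big).
\end{equation}
Taking $u$ real and using Chernoff's bound gives \eqref{tail}.

Choose a basis of $\LL$ and use it to identify $\LL$ with $\Z^{d'}$, where $d'$ is its rank. In these coordinates $\Sigma$ is positive definite, by Corollary \ref{positive}. Put
$$
\mathcal E_t(u)=Ee^{iu\cdot(\bar X_t-vt)}-e^{-tu\cdot\Sigma u/2}.
$$
If $|\operatorname{Re}u|$ is small and $|\operatorname{Im}u|\le t^{-1/2}$, then \eqref{expand} gives
$$
|\mathcal E_t(u)|\le C(t|u|^3+|u|)\,e^{-2ct|u|^2}\le Ct^{-1/2}e^{-ct|u|^2}.
$$
By Cauchy's estimates, at small real $u$ the derivatives of $\mathcal E_t$ of order $j\le d'+1$ are bounded by $Ct^{(j-1)/2}e^{-ct|u|^2}$.

Let $\chi$ be a smooth function with small support which equals one near $0$. As $J_0$ generates $\Z^{d'}$, we have $\min_{z\in J_0}|\cos(u\cdot z/2)|<1$ for every nonzero $u\in[-\pi,\pi]^{d'}$. So by Lemma \ref{char} and Fourier inversion, uniformly in $x\in\Z^{d'}$,
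$$
P(\bar X_t=x)-\gamma_t(x)=(2\pi)^{-d'}\int e^{-iu\cdot(x-vt)}\chi(u)\,\mathcal E_t(u)\,du+O(e^{-ct}).
$$
We bound the integral directly, and also after $d'+1$ integrations by parts. This gives
$$
|P(\bar X_t=x)-\gamma_t(x)|\le Ct^{-(d'+1)/2}\Big(1+\frac{|x-vt|}{\sqrt t}\Big)^{-d'-1}+Ce^{-ct}.
$$
The sum of the right side over $|x-vt|\le t$ is at most $C/\sqrt t$. The remaining sites have exponentially small total mass, both under $\gamma_t$ and, by \eqref{tail}, under the law of $\bar X_t$. This proves \eqref{llt}.

Finally, let $\Gamma$ have law $N(vt,t\Sigma)$ and round it to the nearest point of $\Z^{d'}$. By the mean value theorem, the mass function of the rounded variable is within $C/\sqrt t$ of $\gamma_t$ in $\ell^1$. By \eqref{llt} we can therefore couple $\bar X_t$ and $\Gamma$ so that $|\bar X_t-\Gamma|\le C$ outside probability $C/\sqrt t$. The standard normal density is bounded, so the last assertion of the theorem follows.\qed

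\end{document}
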